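\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\bar{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
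\newcommand{\Zar}{\mathrm{Zar}}

\begin{document}
\title{Unlikely Intersections with a Prescribed Isogeny Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a complex abelian variety. In a family of abelian varieties, the fibers that share an isogeny factor with $B$ lie over a countable union of subvarieties of the base. We prove that the members of this union whose dimension is larger than expected are not Zariski dense, as the Zilber--Pink conjecture predicts. Nothing is assumed about the dimension of the base, the monodromy, the degenerations or the field of definition. For example, the curves of genus $g$ that generate a given abelian fourfold are not Zariski dense in their moduli space. The proof combines the Pila--Zannier strategy with a twist that separates the simple factors of the monodromy group and with a height bound coming from the curvature of the Hodge metric.
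\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $S$ be a smooth irreducible complex variety and let $\cA\to S$ be a polarized abelian scheme of relative dimension $g$. Over the universal cover $\tilde S$ of $S(\CC)$, the rational first homology groups of the fibers are identified with one symplectic vector space $V$. Their Hodge structures define a period map $p$ from $\tilde S$ to the Siegel space $\HH_g$. Let $X\subset\HH_g$ be the smallest weakly special subdomain containing $p(\tilde S)$. It is an orbit of the connected algebraic monodromy group, and we recall its description in Section~\ref{sec:prelim}.

We fix a complex abelian variety $B$, of any dimension, and put $U=H_1(B,\Q)$. For a $\Q$-linear map $\phi:U\to V$ we set
\[
X_\phi=\{x\in X;\ \phi\text{ is a morphism of Hodge structures at }x\}.
\]
Thus $B$ and $\cA_s$ have a common isogeny factor exactly when $s$ has a lift in $p^{-1}(X_\phi)$ for some $\phi\ne0$. We call $s\in S(\CC)$ \emph{atypical for $B$} if there are $\phi$ and a lift $\tilde s\in p^{-1}(X_\phi)$ of $s$ such that the local dimensions satisfy
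\begin{equation}\label{eq:atypical}
\dim S-\dim_{\tilde s}p^{-1}(X_\phi)<\dim X-\dim_{p(\tilde s)}X_\phi .
\end{equation}
In words, keeping $\phi$ a homomorphism imposes fewer conditions on $S$ than on $X$. The subject of this article is the following statement.

\begin{conj}[Zilber--Pink for a prescribed factor]\label{conj:ZP}
The points that are atypical for $B$ are not Zariski dense in $S$.
\end{conj}

This is what the Zilber--Pink conjecture \cite{Pink,Zilber} predicts for the image of $S\times\{B\}$ in the product $A_g\times A_{\dim B}$ of moduli spaces and for the special subvarieties defined by a homomorphism from the second abelian variety to the first. If one only allows isomorphisms $\phi$, then $X_\phi$ is a point and the statement becomes the Andr\'e--Pink--Zannier conjecture for isogeny classes: a subvariety of $A_g$ in which an isogeny class is Zariski dense is weakly special.

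That extreme case is known. Orr \cite{Orr} proved it for curves and obtained partial results in higher dimension, and Richard and Yafaev \cite{RY} proved it in general. Much less is known when $\phi(U)$ is a proper subspace of $V$. Intersections of positive dimension are accessible to functional transcendence \cite{DR,MPT}, but isolated points require lower bounds for Galois orbits, and these in turn require upper bounds for heights. Within an isogeny class the height is controlled by Faltings's isogeny lemma \cite{Faltings}. If $B$ accounts for only a part of $\cA_s$, that lemma says nothing about the complementary factor.

For Hodge generic curves in $A_2$ and elliptic curves $B$ with complex multiplication, the conjecture follows from work of Daw and Orr \cite{DO} if the curve meets the zero-dimensional boundary stratum, and from the recent preprint \cite{OAI} without this assumption. Both results also allow the CM curve to vary. The method of $G$-functions gives Galois bounds on Hodge generic curves in $A_g$ with multiplicative degeneration \cite{DO2}, and it has recently led to the Zilber--Pink conjecture for curves in $A_2$ over $\Qbar$ \cite{OAI2} and in $Y(1)^3$ \cite{Papas}. In all of these works the base is a curve. We prove the conjecture for every base and every $B$.

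\begin{thm}\label{thm:main}
Let $\cA\to S$ be a polarized abelian scheme over a smooth irreducible complex variety and let $B$ be a complex abelian variety. Then the points that are atypical for $B$ lie in a proper closed subvariety of $S$.
\end{thm}

For Hodge generic subvarieties of $A_g$, the theorem takes a numerical form.

\begin{cor}\label{cor:generic}
Let $1\le b\le g$ and let $\mathcal V\subset A_g$ be an irreducible Hodge generic subvariety with
\[
0<\dim\mathcal V<bg-\frac{b(b-1)}2 .
\]
For every complex abelian variety $B$, the points of $\mathcal V$ whose abelian variety has an isogeny factor of dimension at least $b$ in common with $B$ are not Zariski dense in $\mathcal V$.
\end{cor}

The upper bound on $\dim\mathcal V$ cannot be improved; see Section~\ref{sec:corproofs}. Taking $b=1$, we see that a Hodge generic curve in $A_g$ with $g\ge2$ has only finitely many fibers that admit a non-zero homomorphism from $B$. The corollary also applies to the moduli space $M_g$ of curves.

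\begin{cor}\label{cor:curves}
Let $B$ be a complex abelian variety and let $g\ge4$. The smooth projective curves of genus $g$ that admit a morphism to $B$ whose image lies in no translate of an abelian subvariety of dimension at most $3$ are not Zariski dense in $M_g$.
\end{cor}

Our last application concerns the values of abelian integrals at algebraic points. For Gauss's hypergeometric functions, the corresponding finiteness problem of Wolfart was solved with the help of the work of Edixhoven and Yafaev on curves and Hecke orbits \cite{EY}. By a \emph{period} of an abelian variety $A$ over $\Qbar$ we mean a $\Qbar$-linear combination of integrals $\int_\gamma\omega$ with $\gamma\in H_1(A(\CC),\Z)$ and $\omega\in H^1_{\mathrm{dR}}(A/\Qbar)$.

\begin{cor}\label{cor:periods}
Suppose that $\cA\to S$ is defined over $\Qbar$, that its monodromy is Zariski dense in $\Sp_{2g}$ and that $\dim S<g$. Let $\Lambda\subset\CC$ be a finite-dimensional $\Qbar$-vector space. Then the points $s\in S(\Qbar)$ for which $\Lambda$ contains a non-zero period of $\cA_s$ are not Zariski dense in $S$.
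\end{cor}

We follow the strategy of Pila and Zannier \cite{PZ}. After fixing notation in Section~\ref{sec:prelim}, we show in Section~\ref{sec:height} that a homomorphism $B\to\cA_s$ which does not deform forces the height of $s$ to be at most logarithmic in the size of the homomorphism. The reason is that its differential is a small integral point of a vector bundle with non-positive curvature. The argument is modelled on the height inequalities of Habegger \cite{Habegger} and of Dimitrov, Gao and Habegger \cite{DGH}, with the curvature of the Hodge metric in place of the Betti form. In Section~\ref{sec:galois} we combine it with isogeny estimates to bound Galois orbits from below. Sections~\ref{sec:omin} and~\ref{sec:ax} contain the results on point counting and functional transcendence that we need.

The proof is completed in Section~\ref{sec:proof} by induction on the number of simple factors of the monodromy group. Such an induction meets an obstacle, because the abelian scheme need not split along these factors and projecting to some of them then destroys the homomorphism from $B$. We remove the obstacle by a twist of the kind used by Deligne \cite[2.3]{Deligne79} and van Geemen \cite{vG}. It replaces $\cA$ by one abelian scheme for each factor and $B$ by another \emph{fixed} abelian variety, and it leaves the sets $X_\phi$ unchanged. The passage from $\CC$ to $\Qbar$ uses an idea from \cite{CGMM} and \cite{BD}.

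That $B$ is fixed is essential for the height bound. We prove nothing about the locus of all non-simple fibers.

\section{Preliminaries and notation}\label{sec:prelim}

We regard $\Qbar$ as a subfield of $\CC$. We write $f\ll f'$ if $f\le cf'$ for a constant $c$ that depends only on the data fixed at that moment, and never on the varying point or homomorphism. The stable Faltings height is denoted by $h_F$. We write $A_{g,3}=\Gamma(3)\backslash\HH_g$ for the moduli space of principally polarized abelian varieties with symplectic level $3$-structure.

If $(V,\psi)$ is a symplectic $\Q$-vector space, a point $x$ of its Siegel space is a complex structure $J_x$ on $V_\R$ for which $\psi(v,J_xw)$ is symmetric and positive definite. Let $F^0_x\subset V_\CC$ be the $(-\sqrt{-1})$-eigenspace of $J_x$, and define $J_B$ and $F^0_B\subset U_\CC$ in the same way. A real linear map $\phi$ is a morphism of Hodge structures at $x$ if $J_x\phi=\phi J_B$, or equivalently if
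\begin{equation}\label{eq:F0}
\phi(F^0_B)\subset F^0_x .
\end{equation}
Condition \eqref{eq:F0} makes sense for all $\phi\in\Hom(U_\CC,V_\CC)$ and all $x$ in the compact dual $\check X$ of $X$, and it is algebraic in $(\phi,x)$. We use it to define $\check X_\phi\subset\check X$ and $X_\phi=X\cap\check X_\phi$ for all such $\phi$. If $\phi$ is rational and $x\in X_\phi$, then
\begin{equation}\label{eq:image}
X_\phi=\{y\in X;\ J_y=J_x\text{ on }\phi(U)_\R\}.
\end{equation}
So this set depends only on $x$ and on the image of $\phi$, and it can only shrink if the image grows. We use the same letter for a homomorphism of abelian varieties and for its action on homology.

Let $\mathcal B$ and $\cA$ be abelian schemes over a variety $T$, all defined over a subfield $k$ of $\CC$. The scheme $\Hom_T(\mathcal B,\cA)$ is defined over $k$ and is a disjoint union of finite unramified $T$-schemes. Its reduced analytic germ at a complex point $(t,\phi)$ is identified with the germ of the set of points near $t$ at which the parallel transport of $\phi$ is a morphism of Hodge structures. In particular, the dimension of that germ does not change when $(t,\phi)$ is conjugated by an element of $\Aut(\CC/k)$. We call $\phi$ \emph{rigid} if the dimension is zero.

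For a homomorphism $\phi$ between principally polarized abelian varieties, let $\phi^\dagger$ be its adjoint and put $\|\phi\|^2=\Tr(\phi^\dagger\phi)$, the trace being taken on the first homology. This number is invariant under Galois conjugation. The polarizations define Hermitian metrics on the Lie algebras, which we call the Hodge metrics, and $\|\phi\|$ is an upper bound for the operator norm of the differential $d\phi$.

By a \emph{simple Shimura variety} we mean a connected Shimura variety $M_i=\Gamma_i\backslash X_i$ of positive dimension, where $\Gamma_i$ is a torsion-free arithmetic subgroup of a $\Q$-almost simple group $G_i$. We say that it is \emph{of Hodge type} if it comes with an embedding of $X_i$ into a Siegel space as a connected Shimura subdatum, under which $\Gamma_i$ embeds into $\Gamma(3)$. It then carries a principally polarized abelian scheme $\cA_i$ with level $3$-structure. Shimura varieties, their special subvarieties and these abelian schemes are defined over $\Qbar$.

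A weakly special subvariety is the image of a set $Y_1\times\{y\}$, where $Y$ is the domain of a connected Shimura subdatum and $Y=Y_1\times Y_2$ comes from a decomposition of its adjoint group over $\Q$. For a product $M=M_1\times\dots\times M_r$ of simple Shimura varieties and $I\subset\{1,\dots,r\}$, we write $M_I$ and $X_I$ for the partial products and $\pr_I$ for the projections to them. An irreducible subvariety of $M$ lies in no proper weakly special subvariety if and only if it is Hodge generic and none of its projections to the $M_i$ is constant.

Finally, we describe the domain $X$ of the introduction; see \cite[Theorem~1]{Andre} and \cite[\S3]{Moonen}. Let $G$ be the generic Mumford--Tate group of $\cA\to S$, and let $G_1,\dots,G_m$ be the $\Q$-almost simple factors of $G^{\mathrm{der}}$. A subgroup of finite index of the monodromy group lies in an arithmetic subgroup of $G^{\mathrm{der}}$. The period map takes values in a $G(\R)^+$-orbit, which decomposes as $X_1\times\dots\times X_m$. We number the factors so that the $i$-th component of $p$ is non-constant exactly for $i\le r$. Then $X$ is the product of $X_1\times\dots\times X_r$ with a point.

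\section{Height bounds for rigid homomorphisms}\label{sec:height}

In this section, $S$ is a quasi-projective variety, possibly singular, $\cA\to S$ is a principally polarized abelian scheme of relative dimension $g$, and $B$ is a principally polarized abelian variety of dimension $m$. All of them are defined over $\Qbar$. Let $h\ge0$ be the height attached to an immersion of $S$ into a projective space.

\begin{prop}\label{prop:height}
If $s\in S(\Qbar)$ and $\phi:B\to\cA_s$ is rigid, then
\[
h(s)\ll\log(2+\|\phi\|).
\]
\end{prop}

Let $E\to S$ be the total space of the vector bundle $(\Lie\cA)^{\oplus m}$, and fix a basis $t_1,\dots,t_m$ of $\Lie B$ over $\Qbar$. To a homomorphism $\phi:B\to\cA_s$ we attach the point
\[
P_\phi=(s,d\phi(t_1),\dots,d\phi(t_m))\in E .
\]
Let $N:E(\CC)\to\R$ be the square of the Hodge norm, and put
\[
\alpha=\sqrt{-1}\,\partial\bar\partial\log(1+N).
\]

\begin{lem}\label{lem:curvature}
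The form $\alpha$ is semipositive. If an irreducible subvariety $Y\subset E$ of positive dimension contains $P_\phi$ for some rigid $\phi$, then $\alpha|_Y$ is positive definite at some smooth point of $Y(\CC)$.
\end{lem}

\begin{proof}
Locally on $S(\CC)$ we write the fibers as $\CC^g/(\tau\Z^g+\Z^g)$, where $\tau$ is a holomorphic symmetric matrix and $y=\Im\tau$ is positive definite. A point of $E$ is then given by a point of $S$ and vectors $w_1,\dots,w_m\in\CC^g$. The Hodge norm is $|w|^2=\bar w^ty^{-1}w$, and $N=\sum_j|w_j|^2$.

Consider a holomorphic disc in $E(\CC)$, and let $\partial$ and $\bar\partial$ denote the derivatives with respect to its parameter. Put
\[
a_j=y^{-1}w_j,\qquad \xi_j=\partial w_j-(\partial y)a_j,\qquad \eta_j=(\partial y)\bar a_j .
\]
We have $\partial y=\partial\tau/(2\sqrt{-1})$ and $\bar\partial\partial y=0$. Differentiation gives
\begin{equation}\label{eq:da}
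\partial a_j=y^{-1}\xi_j,\qquad \bar\partial a_j=-y^{-1}\bar\eta_j,
\end{equation}
and hence
\[
\partial N=\sum_j\bar a_j^t\xi_j,\qquad \bar\partial\partial N=\sum_j\left(|\xi_j|^2+|\eta_j|^2\right).
\]
By the Cauchy--Schwarz inequality, $|\partial N|^2\le N\sum_j|\xi_j|^2$. Therefore
\begin{equation}\label{eq:levi}
\bar\partial\partial\log(1+N)\ge\frac{\sum_j(|\xi_j|^2+|\eta_j|^2)}{(1+N)^2},
\end{equation}
which proves the first assertion.

If $\alpha$ vanishes on the disc, then so do all $\xi_j$ and $\eta_j$. The $a_j$ are then constant by \eqref{eq:da}, and the vectors $c_j=\tau\bar a_j$ are constant because $\eta_j=0$. As $w_j=ya_j$, the disc satisfies the equations
\begin{equation}\label{eq:leaf}
\tau\bar a_j=c_j,\qquad 2\sqrt{-1}\,w_j=\tau a_j-\bar c_j\qquad(j=1,\dots,m).
\end{equation}
For fixed $a_j$ and $c_j$ these equations are holomorphic.

Now suppose that $\alpha|_Y$ is degenerate at every smooth point, and let $\Omega$ be a small neighbourhood of $P_\phi$ in $Y(\CC)$. For $Q\in\Omega$, let $L_Q\subset\Omega$ be the analytic set defined by \eqref{eq:leaf}, with $a_j$ and $c_j$ given their values at $Q$. It contains $Q$. On a dense open subset of $\Omega$, the variety $Y$ is smooth and $\alpha|_Y$ has locally constant rank. Since $\alpha$ is closed and of type $(1,1)$, its kernel there is tangent to a foliation by complex submanifolds of positive dimension. So $\dim_QL_Q\ge1$ for $Q$ in this dense subset.

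Let us treat $a_j$, $\bar a_j$, $c_j$ and $\bar c_j$ as independent variables. Then \eqref{eq:leaf} defines a complex analytic subset of $\Omega\times\CC^{4gm}$, and $L_Q$ is its fiber over a point of $\CC^{4gm}$ that depends continuously on $Q$. The local fiber dimension of a holomorphic map is upper semicontinuous. Hence $\dim_QL_Q\ge1$ for every $Q\in\Omega$, and in particular for $Q=P_\phi$. By the second equation in \eqref{eq:leaf}, the projection from $L_{P_\phi}$ to $S(\CC)$ is injective. So there are points $s'\ne s$, arbitrarily close to $s$, with
\begin{equation}\label{eq:stay}
\tau(s')\bar a_j=\tau(s)\bar a_j\qquad(j=1,\dots,m),
\end{equation}
where the $a_j$ are taken at $P_\phi$.

In our coordinates, the map from the complex homology $\CC^{2g}$ to the Lie algebra is $(\mu,\nu)\mapsto\tau\mu+\nu$, and $F^0$ is its kernel. The vector in $\overline{F^0}$ that lifts $w_j=d\phi(t_j)$ is $(a_j,-\bar\tau a_j)/(2\sqrt{-1})$. As the $t_j$ span $\Lie B$, these vectors span $\phi(\overline{F^0_B})$. So $\phi(F^0_B)$ is spanned by the vectors $(\bar a_j,-\tau(s)\bar a_j)$. By \eqref{eq:stay} they still lie in $F^0$ at $s'$. This contradicts the rigidity of $\phi$.
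\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:height}]
A rigid homomorphism stays rigid after restriction to a subvariety and after pullback to a finite cover. By induction on $\dim S$, we may therefore assume that $S$ is irreducible and replace it by a finite cover of a dense open subset. By Gabber's lemma \cite{Gabber}, Chow's lemma and resolution of singularities, we may then assume that there are
\begin{itemize}
\item a number field $K$ over which $S$, $\cA$, $B$ and the $t_j$ are defined,
\item a projective flat $\cO_K$-scheme $\mathcal X$ whose generic fiber $\bar S$ is a smooth compactification of $S$ with normal crossings boundary, and
\item a semiabelian scheme $\mathcal G\to\mathcal X$ that extends $\cA$.
\end{itemize}
We take for $h$ an ample height on $\bar S$. After scaling, the $t_j$ lie in the Lie algebra of the N\'eron model of $B$.

The total space $\mathcal E$ of $(\Lie\mathcal G)^{\oplus m}$ is a model of $E$. Let $\mathbb P\to\mathcal X$ be the bundle of lines in $(\Lie\mathcal G)^{\oplus m}\oplus\cO$. The last coordinate is a section $z$ of $\cO(1)$, and $\mathcal E=\{z\ne0\}$.

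For each complex embedding of $K$, choose a continuous Hermitian metric $|\cdot|_0$ on $\Lie\mathcal G$ over the corresponding compact manifold $\bar S(\CC)$, and a Weil function $\lambda\ge2$ for the boundary. The bundle $\Lie\mathcal G$ is the quotient by $F^0$ of the canonical extension of the homology bundle \cite[Chapter~VI]{FC}. So the Hodge metric has logarithmic singularities \cite[\S5]{CKS}: there is a constant $c$ such that
\begin{equation}\label{eq:logsing}
\lambda^{-c}|\cdot|_0\le|\cdot|\le\lambda^{c}|\cdot|_0\qquad\text{on }S(\CC).
\end{equation}

We first bound the height of $P_\phi$ with respect to $\cO(1)$. Let $L$ be a finite extension of $K$ over which $s$ and $\phi$ are defined. The point $s$ extends to an $\cO_L$-point of $\mathcal X$, and the pullback of $\mathcal G$ is the identity component of the N\'eron model of $\cA_s$. By the N\'eron mapping property, $P_\phi$ extends to an $\cO_L$-point of $\mathcal E$. So the finite places contribute nothing when we compute the height with the section $z$, and
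\[
h_{\cO(1)}(P_\phi)=\frac1{2[L:\Q]}\sum_{\sigma:L\to\CC}\log\Bigl(1+\sum_j|d\phi(t_j)|_{0,\sigma}^2\Bigr)+O(1).
\]
At every $\sigma$, the Hodge norm of $d\phi(t_j)$ is $\ll\|\phi\|$. The average of $\lambda(\sigma(s))$ over all $\sigma$ is $\ll1+h(s)$. By \eqref{eq:logsing} and the concavity of the logarithm, we obtain
\begin{equation}\label{eq:small}
h_{\cO(1)}(P_\phi)\ll\log(2+\|\phi\|)+\log(2+h(s)).
\end{equation}

Next, let $Y\subset E$ be an irreducible subvariety over $\Qbar$, of positive dimension, that contains $P_\phi$ for some rigid $\phi$. Let $\hat Y$ be a resolution of its closure in $\mathbb P_{\Qbar}$ on which the preimage of $\bar S\setminus S$ has normal crossings. We claim that $\cO(1)$ is big on $\hat Y$.

Over $S$, the Hodge metric induces a smooth metric on $\cO(1)$. Its curvature on $E$ is a positive multiple of $\alpha$, so its local weights are plurisubharmonic by Lemma~\ref{lem:curvature}. Let $v$ be such a weight on a polydisc in $\hat Y(\CC)$, in which the preimage of the boundary is given by a product $q$ of coordinates. By \eqref{eq:logsing}, $v$ is bounded above by $O(1+\log|\log|q||)$ near $q=0$. So for every $\epsilon>0$ the function $v+\epsilon\log|q|$ is locally bounded above and extends plurisubharmonically. The maximum principle bounds these functions uniformly in $\epsilon$, and therefore $v$ itself extends plurisubharmonically. We obtain a closed positive current in the class $c_1(\cO(1))$ on $\hat Y$. By Lemma~\ref{lem:curvature}, it is smooth and positive definite on a non-empty open set. By a theorem of Boucksom \cite[Theorem~1.2]{Boucksom}, the volume of a line bundle is at least the integral of the top power of the absolutely continuous part of any closed positive current in its class. This proves the claim.

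By Kodaira's lemma and the height machine, the claim gives
\begin{equation}\label{eq:big}
h(s)\ll\max\{1,h_{\cO(1)}(P)\}
\end{equation}
for all algebraic points $P$ of a dense open subset of $Y$, where $s$ is the image of $P$ in $S$. By Noetherian induction on $Y$, starting with $Y=E$, inequality \eqref{eq:big} holds for all points $P=P_\phi$ with $\phi$ rigid. Together with \eqref{eq:small} it yields $h(s)\ll\log(2+\|\phi\|)+\log(2+h(s))$, and the proposition follows.
\end{proof}

\section{Galois orbit bounds}\label{sec:galois}

We use the isogeny theorem of Masser and W\"ustholz \cite{MW} in the form given by Gaudron and R\'emond \cite[Th\'eor\`eme~1.4]{GR}, and a result of Orr \cite[Proposition~4.2]{Orr}.

\begin{thm}[Masser--W\"ustholz, Gaudron--R\'emond]\label{thm:MW}
Let $A$ and $A'$ be abelian varieties of dimension $g$ that are defined and isogenous over a number field $L$. There is an isogeny $A'\to A$ of degree at most $c\,([L:\Q]\max\{1,h_F(A)\})^{\kappa}$, where $c$ and $\kappa$ depend only on $g$.
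\end{thm}

\begin{prop}[Orr]\label{prop:orr}
Let $B_*$ be a principally polarized abelian variety with a fixed basis of $H_1(B_*,\Z)$. For every symmetric positive definite $q\in\End(B_*)$ there is $\theta\in\Aut(B_*)$ such that the entries of the matrix of $\theta^\dagger q\theta$ are $\ll\deg q$.
\end{prop}

The second result allows one to bound a homomorphism that does not respect the polarizations, after composing it with an automorphism. We use it as in \cite[\S4]{Orr} and \cite[Proposition~3.3]{Dill}.

Let $S$ be a quasi-projective variety over a number field $K$, with a height $h$ as before. Let $\cA_1,\dots,\cA_r$ be principally polarized abelian schemes over $S$ with level $3$-structure. Let $B=\prod_jB_j^{\,l}$, where the $B_j$ are principally polarized, geometrically simple and pairwise non-isogenous, and $l$ is at least the relative dimension of each $\cA_i$. We assume that the $B_j$ and their $3$-torsion points are defined over $K$.

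\begin{prop}\label{prop:galois}
There is a constant $\kappa$ with the following property. Suppose that $s\in S(\Qbar)$ admits a rigid homomorphism $B\to\prod_i\cA_{i,s}$, and put $d=[K(s):K]$. Then $h(s)\ll1+\log d$. Moreover, for each $i$ there is $\phi_i:B\to\cA_{i,s}$ such that
\begin{enumerate}[label=(\roman*)]
\item the image of $\phi_i$ contains the image of every homomorphism $B\to\cA_{i,s}$,
\item $\|\phi_i\|\ll d^\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $i$ and write $A=\cA_{i,s}$. Let $C\subset A$ be the sum of the images of all homomorphisms $B\to A$, and let $C^\perp$ be its complement with respect to the polarization. No $B_j$ is an isogeny factor of $C^\perp$, and $C$ is isogenous to one of the finitely many products $B_*=\prod_jB_j^{\,l_j}$ with $l_j\le l$. The $3$-torsion of $B\times A$ is rational over $K(s)$, so all its endomorphisms and abelian subvarieties are defined over $K(s)$ by Silverberg's theorem \cite{Silverberg}. We also have $h_F(A)\ll1+h(s)$ by the comparison of heights in \cite[\S3]{Faltings}. So Theorem~\ref{thm:MW} provides an isogeny $B_*\times C^\perp\to A$ of degree
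\[
D\ll(d(1+h(s)))^{\kappa_1},
\]
where $\kappa_1$ is a constant.

This isogeny maps $B_*$ onto $C$ and $C^\perp$ onto $C^\perp$, since $C$ and $C^\perp$ have no common factor. It therefore factors through the addition map $C\times C^\perp\to A$, whose degree is $|C\cap C^\perp|$. Let $\chi:B_*\to A$ be its restriction to $B_*$. Then $|\ker\chi|\cdot|C\cap C^\perp|\le D$. The polarization induced on $C$ has kernel $C\cap C^\perp$, so
\[
\deg(\chi^\dagger\chi)=|\ker\chi|^2\,|C\cap C^\perp|\le D^2 .
\]
By Proposition~\ref{prop:orr} there is $\theta\in\Aut(B_*)$ with $\|\chi\theta\|\ll D$. Let $\phi_i$ be the composite of $\chi\theta$ with a coordinate projection $B\to B_*$. It satisfies (i), and
\begin{equation}\label{eq:phibound}
\|\phi_i\|\ll(d(1+h(s)))^{\kappa_1}.
\end{equation}

By (i) and the observation after \eqref{eq:image}, every homomorphism $B\to\prod_i\cA_{i,s}$ deforms wherever $\phi=(\phi_1,\dots,\phi_r)$ does. Hence $\phi$ is rigid. Proposition~\ref{prop:height} and \eqref{eq:phibound} give $h(s)\ll1+\log d+\log(1+h(s))$, so $h(s)\ll1+\log d$. Substituting this into \eqref{eq:phibound} proves (ii).
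\end{proof}

To count points, we need to bound the matrix of a homomorphism. Let $\mathcal F_g\subset\HH_g$ be Siegel's fundamental domain.

\begin{lem}\label{lem:matrix}
Fix a basis of $H_1(B,\Z)$. Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $L\subset\CC$, and write $A(\CC)=\CC^g/(\tau\Z^g+\Z^g)$ with $\tau\in\mathcal F_g$. The entries of the integer matrix of any homomorphism $\phi:B\to A$ are
\[
\ll\|\phi\|\,([L:\Q]\max\{1,h_F(A)\})^{1/2}.
\]
\end{lem}

\begin{proof}
Put $y=\Im\tau$. The square of the norm of the period $\tau\mu+\nu$ is
\begin{equation}\label{eq:periodnorm}
\mu^ty\mu+(\nu+(\Re\tau)\mu)^ty^{-1}(\nu+(\Re\tau)\mu).
\end{equation}
Let $\rho$ be the least norm of a non-zero period. Masser's matrix lemma (see \cite{Autissier}) says that the average of $\rho^{-2}$ over the complex embeddings of $L$ is $\ll\max\{1,h_F(A)\}$. The matrix $y$ is Minkowski-reduced, so as a quadratic form it is comparable to its diagonal, whose entries are at least $\sqrt3/2$. Taking $\mu=0$ and for $\nu$ a standard basis vector, we find that all eigenvalues of $y$ are $\gg1$ and $\ll\rho^{-2}\ll[L:\Q]\max\{1,h_F(A)\}$. The image under $\phi$ of a basis vector of $H_1(B,\Z)$ has norm $\ll\|\phi\|$. As $\Re\tau$ is bounded, the lemma follows from \eqref{eq:periodnorm}.
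\end{proof}

\section{o-Minimality and definability}\label{sec:omin}

Definable means definable in the structure $\R_{\mathrm{an},\exp}$, which is o-minimal and has analytic cell decomposition \cite{vdDM}. We need the following case of the refinement of the Pila--Wilkie theorem in \cite[Corollary~7.2]{HP}.

\begin{thm}[Habegger--Pila]\label{thm:HP}
Let $\mathcal Z\subset\R^k\times\R^l$ be definable and let $\epsilon>0$. There is a constant $c$ with the following property. Suppose that $T\ge1$ and that for more than $cT^\epsilon$ points $x\in\R^l$ there is $\phi\in\Z^k$, with entries at most $T$ in absolute value, such that $(\phi,x)\in\mathcal Z$. Then there is a real analytic map $t\mapsto(\phi(t),x(t))$ from $(0,1)$ to $\mathcal Z$ such that $\phi(t)$ is semialgebraic and $x(t)$ is not constant.
\end{thm}

Peterzil and Starchenko \cite{PS} proved that the uniformization $\HH_g\to A_{g,3}$ is definable on every finite union of $\Sp_{2g}(\Z)$-translates of $\mathcal F_g$. We record a consequence.

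\begin{lem}\label{lem:definable}
Let $M_i=\Gamma_i\backslash X_i$ be a simple Shimura variety of Hodge type, with $X_i\subset\HH_g$. There is a finite set $\Delta\subset\Sp_{2g}(\Z)$ such that the restriction of $u_i:X_i\to M_i$ to $\mathcal D_i=X_i\cap\Delta\mathcal F_g$ is surjective and definable.
\end{lem}

\begin{proof}
The connected components of $\HH_g\times_{A_{g,3}}M_i$ are the sets
\[
\{(\gamma x,u_i(x));\ x\in X_i\}\qquad(\gamma\in\Gamma(3)).
\]
Let $\mathcal F$ be a finite union of translates of $\mathcal F_g$ that maps onto $A_{g,3}$. The set $\mathcal F\times_{A_{g,3}}M_i$ is definable, so it meets only finitely many of these components, say those of $\gamma_1,\dots,\gamma_k$. Choose $\Delta$ with $\Delta\mathcal F_g=\bigcup_j\gamma_j^{-1}\mathcal F$. Then $u_i(\mathcal D_i)=M_i$. The graph of $u_i|_{\mathcal D_i}$ is a union of connected components of the definable set $\Delta\mathcal F_g\times_{A_{g,3}}M_i$, hence definable.
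\end{proof}

\section{Functional transcendence}\label{sec:ax}

Let $M=M_1\times\dots\times M_r$ be a product of simple Shimura varieties, with uniformization $u:X\to M$. For an irreducible subvariety $Z\subset M$, let $\langle Z\rangle$ be the smallest weakly special subvariety containing it, and put $\delta(Z)=\dim\langle Z\rangle-\dim Z$. If $Z$ lies in a subvariety $S$, it is called \emph{weakly optimal in $S$} if $\delta(Z')>\delta(Z)$ for every irreducible $Z'$ with $Z\subsetneq Z'\subset S$. For an irreducible germ $A$ of a complex analytic subset of $X$, we denote its Zariski closure in $\check X$ by $A^{\Zar}$.

The first of the next two results is the Ax--Schanuel theorem \cite[Theorem~1.1]{MPT}, applied inside $\langle Z\rangle$. The second was deduced from the first in \cite[Proposition~6.3]{DR}; see also \cite[Theorem~8.2]{Gao}.

\begin{thm}[Mok--Pila--Tsimerman]\label{thm:AS}
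If $Z$ is the Zariski closure of $u(A)$, then $\delta(Z)\le\dim A^{\Zar}-\dim A$.
\end{thm}

\begin{thm}[Daw--Ren]\label{thm:DR}
Let $S\subset M$ be an irreducible closed subvariety. There are finitely many domains $Y\subset X$ of connected Shimura subdata, each with a splitting $Y=Y_1\times Y_2$ over $\Q$, such that for every $Z$ that is weakly optimal in $S$ we have $\langle Z\rangle=u(Y_1\times\{y\})$ for one of them and some $y\in Y_2$.
\end{thm}

We will use them through the following statement.

\begin{prop}\label{prop:ax}
Let $S\subset M$ be an irreducible closed Hodge generic subvariety. There is a dense Zariski open subset $S^*\subset S$, defined over $\Qbar$ if $S$ is, with the following property. For every irreducible analytic germ $A\subset u^{-1}(S)$ at a point of $u^{-1}(S^*)$, there is a partition $\{1,\dots,r\}=I\sqcup J$ such that $\pr_I$ is constant on $A$ and
\begin{equation}\label{eq:ax}
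\dim A+\dim\pr_I(S)+(\dim X_J-\dim A^{\Zar})\le\dim S .
\end{equation}
\end{prop}

\begin{proof}
Remove from $S$ the special subvarieties $u(Y)$ for those $Y$ in Theorem~\ref{thm:DR} that differ from $X$. None of them contains $S$. For each $I$, remove also the points at which the fiber of $\pr_I|_S$ has dimension greater than $\dim S-\dim\pr_I(S)$. Let $S^*$ be what remains.

Let $Z_0$ be the Zariski closure of $u(A)$. Choose $Z$ maximal among the irreducible subvarieties of $S$ that contain $Z_0$ and satisfy $\delta(Z)\le\delta(Z_0)$. Then $Z$ is weakly optimal. Since it meets $S^*$, the domain attached to it by Theorem~\ref{thm:DR} is $X$. Thus $\langle Z\rangle$ is a fiber of $\pr_I$ for some $I$. In particular $\pr_I$ is constant on $A$, and $\dim Z\le\dim S-\dim\pr_I(S)$. Theorem~\ref{thm:AS} now gives
\[
\dim X_J-\dim S+\dim\pr_I(S)\le\delta(Z)\le\delta(Z_0)\le\dim A^{\Zar}-\dim A.\qedhere
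\]
\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollaries}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection{Reduction to a product of simple Shimura varieties}

We use the notation from the end of Section~\ref{sec:prelim} and identify $X$ with $X_1\times\dots\times X_r$.

\begin{prop}\label{prop:twist}
There are simple Shimura varieties of Hodge type $M_i=\Gamma_i\backslash X_i$ for $i=1,\dots,r$, each parametrizing Hodge structures on a $\Q$-vector space $V'$ of dimension $4g$, and a complex abelian variety $B'$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item After replacing $S$ by a finite \'etale cover, the period map descends to a morphism $f:S\to M_1\times\dots\times M_r$ whose image lies in no proper weakly special subvariety.
\item For every $\Q$-linear $\phi:U\to V$ with $X_\phi\ne\emptyset$, there are $\Q$-linear maps $\phi_i:H_1(B',\Q)\to V'$ such that $X_\phi=\prod_i(X_i)_{\phi_i}$.
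\end{enumerate}
\end{prop}

\begin{proof}
Let $\psi$ be the polarization of $V$, and let $Z$ be the center of $\End_G(V)$. It is a product of totally real fields and CM fields, on which the Rosati involution is complex conjugation. Let $F\subset Z$ be the subalgebra fixed by this involution. For each homomorphism $\sigma:F\to\R$, let $\epsilon_\sigma\in F\otimes\R$ be the corresponding idempotent and put $V_\sigma=\epsilon_\sigma V_\R$. These spaces are $G(\R)$-stable and mutually orthogonal. The isotypic components of $V_\CC$ under $G$ are indexed by the homomorphisms $Z\to\CC$. So $V_\sigma\otimes\CC$ is either isotypic or the sum of two complex conjugate isotypic components.

Each $J_x$ lies in $\Lie G_\R$. We decompose it as
\[
J_x=J_0+J_{1,x}+\dots+J_{m,x}
\]
with $J_0$ central and $J_{i,x}\in\Lie G_{i,\R}$. Here $J_0$ is independent of $x$, lies in $Z\otimes\R$ and satisfies $\bar J_0=-J_0$. The element $J_{i,x}$ depends only on the coordinate $x_i$ and determines it. Let $\Sigma_i$ be the set of $\sigma$ such that $J_{i,x}$ is non-zero on $V_\sigma$. It does not depend on $x$.

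\emph{The sets $\Sigma_i$ are pairwise disjoint.} Indeed, an irreducible constituent of $V_\sigma\otimes\CC$ is a tensor product of a character of the center and of irreducible representations of the $\Lie G_{i,\CC}$. On the $i$-th tensor factor, $J_{i,x}$ is semisimple of trace zero, so it has at least two eigenvalues if $\sigma\in\Sigma_i$. If this happened for two indices $i$, then $J_x$ would have at least three eigenvalues, whereas $J_x^2=-1$. It follows that $J_x|_{V_\sigma}$ depends only on $x_i$ if $\sigma\in\Sigma_i$, and that it is constant on $X$ if $\sigma$ lies in none of $\Sigma_1,\dots,\Sigma_r$.

\emph{The twist.} Fix $i\le r$. Put $V'=V\otimes_\Q\Q(\sqrt{-1})$, viewed as a $\Q$-vector space. It is a module over $Z'=Z\otimes_\Q\Q(\sqrt{-1})$, which we equip with the tensor product of the two conjugations. On $V'_\R=\bigoplus_\sigma V_\sigma\otimes_\R\CC$, define a complex structure by
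\begin{equation}\label{eq:twist}
J'_x=\begin{cases}J_x\otimes1&\text{on }V_\sigma\otimes_\R\CC\text{ for }\sigma\in\Sigma_i,\\ 1\otimes\sqrt{-1}&\text{on }V_\sigma\otimes_\R\CC\text{ for }\sigma\notin\Sigma_i.\end{cases}
\end{equation}
It depends only on $x_i$. The map $x_i\mapsto J'_x$ is injective, holomorphic and $G_i(\R)^+$-equivariant. We have $J'_x=J_{i,x}\otimes1+\zeta$, where
\[
\zeta=\sum_{\sigma\in\Sigma_i}\epsilon_\sigma J_0\otimes1+\sum_{\sigma\notin\Sigma_i}\epsilon_\sigma\otimes\sqrt{-1}\in Z'\otimes\R,\qquad\bar\zeta=-\zeta .
\]

To polarize these Hodge structures, let $\mathcal P$ be the $\Q$-vector space of $G_i$-invariant alternating forms on $V'$ for which the adjoint of each $z\in Z'$ is $\bar z$. For every $\psi'\in\mathcal P_\R$, the operator $J'_x$ is skew-adjoint, so $\psi'(\cdot,J'_x\cdot)$ is symmetric. Fix a point $o\in X$, and take the orthogonal sum over $\sigma$ of the forms
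\[
(v\otimes a,w\otimes b)\longmapsto\begin{cases}\psi(v,w)\Re(\bar ab)&(\sigma\in\Sigma_i),\\ \psi(v,J_ow)\Im(\bar ab)&(\sigma\notin\Sigma_i).\end{cases}
\]
For $\sigma\notin\Sigma_i$, the operator $J_o|_{V_\sigma}$ commutes with $G_i$, because $J_{i,o}$ vanishes on $V_\sigma$. So this sum lies in $\mathcal P_\R$. Its associated symmetric form at $o$ is positive definite. Positivity is an open condition, so some rational $\psi'\in\mathcal P$ polarizes $J'_o$. By equivariance it polarizes every $J'_x$.

Thus $X_i$ is embedded in the Siegel space of $(V',\psi')$. It is the domain of a connected Shimura subdatum, whose group is generated by $G_i$, the scalars and the torus $\{z\bar z=1\}$ of $Z'$. Choose a symplectic basis of $V'$, and let $\Gamma_i$ be the group of elements of $G_i(\Q)\cap G_i(\R)^+$ that lie in $\Gamma(3)$. This defines $M_i$.

\emph{Proof of (i).} Choose torsion-free arithmetic subgroups $\Gamma_i\subset G_i(\Q)$ also for $i>r$. Then $\Gamma_1\cdots\Gamma_m$ is arithmetic in $G^{\mathrm{der}}$, so it contains the monodromy group of a finite \'etale cover of $S$. On this cover, $p$ descends to a holomorphic map $f$, which is algebraic by Borel's theorem. Its image is Hodge generic by the choice of $G$, and none of its components is constant by the choice of $r$.

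\emph{Proof of (ii).} Choose $x\in X_\phi$ and put $W=F\phi(U)\subset V$. All the $J_y$ commute with $F$. So by \eqref{eq:image}, a point $y\in X$ lies in $X_\phi$ if and only if $J_y=J_x$ on $\epsilon_\sigma W_\R$ for every $\sigma$. This condition is empty unless $\sigma\in\Sigma_i$ for some $i\le r$, and then it involves only $y_i$. Fix $i$ again and put $W'=W\otimes_\Q\Q(\sqrt{-1})$. This is a Hodge substructure of $(V',J'_x)$. By \eqref{eq:twist}, the conditions for $\sigma\in\Sigma_i$ say precisely that $J'_y=J'_x$ on $W'_\R$.

As a Hodge structure with $F$-action, $(W,J_x)$ is a quotient of $U\otimes_\Q F$, which is semisimple as such. So there are only finitely many possibilities for its isomorphism class as $\phi$ and $x$ vary. By \eqref{eq:twist}, this class and the set $\Sigma_i$ determine the isomorphism class of the polarizable Hodge structure $(W',J'_x)$. Hence only finitely many isogeny classes of abelian varieties arise from the spaces $W'$, for all $\phi$, $x$ and $i$. Let $B'$ be a product of representatives of these classes. Then there is a morphism of Hodge structures $\phi_i:H_1(B',\Q)\to(V',J'_x)$ with image $W'$, and (ii) follows from \eqref{eq:image}.
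\end{proof}

Let $S'$ be the Zariski closure of $f(S)$. On a dense open subset of $S$, the fibers of $f$ have dimension $\dim S-\dim S'$. There, by Proposition~\ref{prop:twist}(ii), inequality \eqref{eq:atypical} implies the corresponding inequality for $S'$ and $\prod_i(X_i)_{\phi_i}$. We rename $S'$ and $B'$ as $S$ and $B$, and arrive at the following situation.

Let $u:X\to M=M_1\times\dots\times M_r$ be the uniformization of a product of simple Shimura varieties of Hodge type, and let $\cA_i$ be the abelian scheme pulled back from $M_i$. Let $S\subset M$ be an irreducible closed subvariety that lies in no proper weakly special subvariety. Put
\[
R=\{1,\dots,r\},\qquad n=\dim S,\qquad n_I=\dim\pr_I(S)\quad(I\subset R).
\]
For a point $s\in S$ with lift $x\in X$, and a tuple $\phi=(\phi_i)$ of homomorphisms $\phi_i:B\to\cA_{i,s}$, put $X_\phi=\prod_i(X_i)_{\phi_i}$ and
\[
e_i=\dim X_i-\dim_{x_i}(X_i)_{\phi_i},\qquad e_I=\sum_{i\in I}e_i,\qquad k=\dim_x(u^{-1}(S)\cap X_\phi).
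\]
We call $(s,\phi)$ atypical if $k>n-e_R$. It remains to prove the following.

\begin{prop}\label{prop:product}
The points $s$ that belong to an atypical pair $(s,\phi)$ are not Zariski dense in $S$.
\end{prop}

\subsubsection{The induction}

We argue by induction on $r$. For $r=0$ there are no atypical pairs. Let $r\ge1$, so that $n\ge1$. By \eqref{eq:image}, only the images of the $\phi_i$ matter. So we may replace $B$ by $\prod_jB_j^{\,l}$, where the $B_j$ are principally polarized representatives of the isogeny classes of its simple factors and $l$ is at least the relative dimension of each $\cA_i$.

Let $I$ be a proper subset of $R$. The closure of $\pr_I(S)$ lies in no proper weakly special subvariety of $M_I$. If $e_I>n_I$, then $(\pr_I(s),(\phi_i)_{i\in I})$ is an atypical pair for this closure. So by induction there is a dense Zariski open subset $S^\circ$ of the set $S^*$ from Proposition~\ref{prop:ax} such that
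\begin{equation}\label{eq:induction}
e_I\le n_I\quad\text{for all }I\subsetneq R,\text{ all }s\in S^\circ\text{ and all }\phi .
\end{equation}

\begin{lem}\label{lem:isolated}
If $(s,\phi)$ is atypical and $s\in S^\circ$, then $k=0$ and $n<e_R$.
\end{lem}

\begin{proof}
Suppose that $k\ge1$, and let $A$ be an irreducible component of dimension $k$ of the germ of $u^{-1}(S)\cap X_\phi$ at $x$. Let $R=I\sqcup J$ be given by Proposition~\ref{prop:ax}. We have $I\ne R$, since $A$ is not a point. The irreducible variety $A^{\Zar}$ passes through $x$ and lies in $\{x_I\}\times\prod_{i\in J}(\check X_i)_{\phi_i}$. So $\dim A^{\Zar}\le\dim X_J-e_J$. Now \eqref{eq:ax} and \eqref{eq:induction} give $k+e_R\le k+n_I+e_J\le n$, which contradicts atypicality. Hence $k=0$, and atypicality means that $n<e_R$.
\end{proof}

\subsubsection{Reduction to algebraic points}

\begin{lem}\label{lem:algebraic}
After shrinking $S^\circ$, every point $s\in S^\circ$ that belongs to an atypical pair lies in $M(\Qbar)$.
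\end{lem}

\begin{proof}
The simple factors of the derived Mumford--Tate group of $B$ define a product $M'=\prod_{i\in R'}M_i$ of simple Shimura varieties, where $R'$ is a possibly empty index set disjoint from $R$. For small enough arithmetic groups, $M'$ carries an abelian scheme $\mathcal B$ over $\Qbar$ whose fiber at a Hodge generic point $\beta\in M'(\CC)$ is $B$. Let $X'$ be the domain of $M'$. Let $\mathcal S\subset M\times M'$ be the smallest subvariety defined over $\Qbar$ that contains $S\times\{\beta\}$. It is irreducible.

The variety $\mathcal S$ is Hodge generic. Indeed, a special subvariety containing it maps onto $M'$, because $\beta$ is Hodge generic. It contains the fiber $M\times\{\beta\}$, because $S$ lies in no proper weakly special subvariety. By homogeneity all fibers of its domain over $X'$ have the same dimension, so it equals $M\times M'$. Let $\mathcal S^*\subset\mathcal S$ be given by Proposition~\ref{prop:ax}. It is defined over $\Qbar$ and so it meets $S\times\{\beta\}$. We shrink $S^\circ$ so that $S^\circ\times\{\beta\}\subset\mathcal S^*$.

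Next we spread out. Choose irreducible varieties $T$ and $\mathcal Y\subset T\times M\times M'$ over $\Qbar$ such that $S\times\{\beta\}$ is the fiber of $\mathcal Y$ over a point $t\in T(\CC)$ that is generic over $\Qbar$. The projection $\mathcal Y\to\mathcal S$ is dominant. On a dense open subset defined over $\Qbar$, its fibers have dimension $\dim T+n-\dim\mathcal S$. We shrink $S^\circ$ so that $\{t\}\times S^\circ\times\{\beta\}$ lies in this subset. For $s\in S^\circ$, let $Z$ be the smallest subvariety over $\Qbar$ that contains $(s,\beta)$. Then
\[
\dim T\le\trdeg_{\Qbar}\Qbar(t,s,\beta)\le\dim Z+\dim T+n-\dim\mathcal S,
\]
that is,
\begin{equation}\label{eq:codim}
\dim\mathcal S-\dim Z\le n .
\end{equation}

Now let $(s,\phi)$ be atypical with $s\in S^\circ$, and let $(x,x')$ be a lift of $(s,\beta)$. The closure over $\Qbar$ of the point $(s,\beta,\phi)$ in $\Hom_{M\times M'}(\mathcal B,\prod_i\cA_i)$ is finite over $Z$ and maps onto it. One of its analytic branches gives an irreducible germ $A\subset X\times X'$ at $(x,x')$, of dimension $\dim Z$ and lying over $Z$, along which $\phi$ remains a morphism of Hodge structures. Let $R\sqcup R'=I\sqcup J$ be given by Proposition~\ref{prop:ax} for $\mathcal S$ and $A$.

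Consider the algebraic set of those $(y,y')\in\check X\times\check X'$ that have the same $I$-coordinates as $(x,x')$ and satisfy $\phi_i(F^0_{y'})\subset F^0_{y_i}$ for all $i\in R$. It contains $A$. Its fiber over $x'$ has dimension $\dim X_{R\cap J}-e_{R\cap J}$ at $x$, and its image in $\check X'$ has dimension at most $\dim X_{R'\cap J}$. So $\dim A^{\Zar}\le\dim X_J-e_{R\cap J}$. By \eqref{eq:ax} and \eqref{eq:codim},
\[
n_{R\cap I}+e_{R\cap J}\le\dim\pr_I(\mathcal S)+e_{R\cap J}\le\dim\mathcal S-\dim Z\le n .
\]
If $R\cap I\ne R$, then \eqref{eq:induction} gives $e_R\le n$, contrary to Lemma~\ref{lem:isolated}. So $R\subset I$. The projection to $M$ is therefore constant on $A$, hence on $Z$. As $Z$ is defined over $\Qbar$, so is $s$.
\end{proof}

\subsubsection{Counting the conjugates}

Suppose that Proposition~\ref{prop:product} fails. By Lemma~\ref{lem:algebraic}, the set $\Xi$ of points of $S^\circ$ that belong to an atypical pair is then Zariski dense and consists of algebraic points. So $S$ and $S^*$ are defined over $\Qbar$, and $\Xi$ is infinite.

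Let $B_0$ be the product of the $B_j^{\,l}$ for those $B_j$ that can be defined over $\Qbar$. An abelian subvariety of an abelian variety over $\Qbar$ is defined over $\Qbar$, and so is everything isogenous to it. Hence for $s\in\Xi$ every homomorphism $B\to\cA_{i,s}$ factors through the projection to $B_0$. So we may replace $B$ by $B_0$, and \eqref{eq:induction} remains true. Choose a number field $K$ over which the following are defined: the $M_i$, the $\cA_i$ with their level structures, $S$, $S^*$, and the remaining $B_j$ with their $3$-torsion points.

Let $s\in\Xi$ and $d=[K(s):K]$. By Lemma~\ref{lem:isolated}, the atypical tuple at $s$ is a rigid homomorphism $B\to\prod_i\cA_{i,s}$ over $S$, and $n<e_R$. We replace this tuple by the tuple $\phi$ from Proposition~\ref{prop:galois}. The images can only grow, so the $e_i$ can only increase. Thus we have
\begin{equation}\label{eq:numerics}
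n<e_R,\qquad e_I\le n_I\ \ (I\subsetneq R),\qquad\|\phi_i\|\ll d^\kappa,\qquad h(s)\ll1+\log d .
\end{equation}
After passing to an infinite subset of $\Xi$, we may assume that $(e_1,\dots,e_r)$ does not depend on $s$. By the last inequality and Northcott's theorem, $d$ is unbounded on this subset.

Let $\mathcal D=\prod_i\mathcal D_i$ with $\mathcal D_i$ as in Lemma~\ref{lem:definable}. Let $\mathcal Z$ be the set of pairs $(\phi,x)$, where $\phi=(\phi_i)$ is a tuple of real matrices representing linear maps from $H_1(B,\R)$ to the homology of the $\cA_i$, such that
\[
x\in\mathcal D\cap u^{-1}(S^*)\cap X_\phi\quad\text{and}\quad\dim_{x_i}(X_i)_{\phi_i}=\dim X_i-e_i\ \text{ for all }i\in R.
\]
The sets $(X_i)_{\phi_i}$ form a semialgebraic family, so $\mathcal Z$ is definable. It does not depend on $s$.

For $\sigma\in\Gal(\Qbar/K)$, choose a lift $x_\sigma\in\mathcal D$ of $\sigma(s)\in S^*$, and let $\phi_\sigma$ be the tuple of integer matrices of the homomorphisms $\sigma(\phi_i):B\to\cA_{i,\sigma(s)}$. The local dimensions of the schemes $\Hom_{M_i}(B\times M_i,\cA_i)$ are Galois invariant, so $(\phi_\sigma,x_\sigma)\in\mathcal Z$. Each $\mathcal D_i$ lies in finitely many translates of Siegel's fundamental domain. By Lemma~\ref{lem:matrix} and \eqref{eq:numerics}, the entries of $\phi_\sigma$ are therefore $\ll d^{\kappa+1}$. There are at least $d$ distinct points among the $x_\sigma$.

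We apply Theorem~\ref{thm:HP} with $\epsilon=1/(2\kappa+2)$ and $d$ large. It gives a real analytic path $(\phi(t),x(t))$ in $\mathcal Z$ with $\phi(t)$ semialgebraic and $x(t)$ non-constant. Choose $t_0$ with $x'(t_0)\ne0$, and extend $x(t)$ holomorphically to a small complex disc around $t_0$. Its image defines an irreducible germ $A$ of dimension $1$ at $x(t_0)\in u^{-1}(S^*)$. By the identity theorem, $A\subset u^{-1}(S)$, and $A^{\Zar}$ is the Zariski closure of any short real arc of the path $x(t)$ around $t_0$. Let $R=I\sqcup J$ be given by Proposition~\ref{prop:ax}. As before, $I\ne R$.

Since $\phi(t)$ is semialgebraic, it lies in a complex algebraic set $\mathcal C$ of tuples of matrices with $\dim\mathcal C\le1$. Consider the algebraic set
\[
\{(\phi,y)\in\mathcal C\times\check X_J;\ \phi_i(F^0_B)\subset F^0_{y_i}\text{ for all }i\in J\}.
\]
It contains the path $(\phi(t),x_J(t))$. By the definition of $\mathcal Z$, its fiber over $\phi(t_0)$ has dimension $\dim X_J-e_J$ at $x_J(t_0)$. So its irreducible components through $(\phi(t_0),x_J(t_0))$ have dimension at most $1+\dim X_J-e_J$. These components contain the path for $t$ near $t_0$, and $\pr_I$ is constant on $A$. Hence
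\[
\dim A^{\Zar}\le1+\dim X_J-e_J .
\]
Inequality \eqref{eq:ax} now gives $n_I+e_J\le n$. Since $e_I\le n_I$, we obtain $e_R\le n$, which contradicts \eqref{eq:numerics}. This proves Proposition~\ref{prop:product}, and with it Theorem~\ref{thm:main}.\qed

\subsection{Proof of Corollaries \ref{cor:generic}, \ref{cor:curves} and \ref{cor:periods}}\label{sec:corproofs}

Suppose that $X=\HH_g$, that $x\in X_\phi$ and that $\phi(U)$ has dimension $2b'$. By \eqref{eq:image}, $X_\phi$ is the Siegel space of the orthogonal complement of $\phi(U)$. Its codimension is
\begin{equation}\label{eq:siegelcodim}
\frac{g(g+1)}2-\frac{(g-b')(g-b'+1)}2=b'g-\frac{b'(b'-1)}2,
\end{equation}
which increases with $b'\le g$. If this number exceeds $\dim S$, then every point with a lift in $p^{-1}(X_\phi)$ is atypical.

For Corollary~\ref{cor:generic}, let $S$ be the smooth locus of an irreducible component of the preimage of $\mathcal V$ in $A_{g,3}$. The derived generic Mumford--Tate group is $\Sp_{2g}$ and the period map is not constant, so $X=\HH_g$. The corollary follows from \eqref{eq:siegelcodim} and Theorem~\ref{thm:main}.

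To see that its bound is sharp, let $\dim B=b$ and let $\phi$ be injective with $x\in X_\phi$. In every dimension from $bg-b(b-1)/2$ to $\dim A_g$, there is a Hodge generic subvariety with a smooth branch that meets $X_\phi$ transversally at $x$, for instance a very general complete intersection through the image of $x$. Any nearby point of this branch is $\gamma x$ with $\gamma\in\Sp_{2g}(\R)$ close to the identity, and $\gamma X_\phi$ is still transversal to the branch there. Approximating $\gamma$ by elements of $\Sp_{2g}(\Q)$ shows that the points with $B$ as an isogeny factor are dense in the branch near $x$.

For Corollary~\ref{cor:curves}, note that the Jacobian of such a curve has an isogeny factor of dimension at least $4$ in common with $B$. The Torelli locus is Hodge generic, and its dimension $3g-3$ is less than $4g-6$ for $g\ge4$. So Corollary~\ref{cor:generic} applies with $b=4$.

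For Corollary~\ref{cor:periods}, let $\mathcal P(C)\subset\CC$ be the space of periods of a simple abelian variety $C$ over $\Qbar$. By W\"ustholz's analytic subgroup theorem, the sum of the spaces $\mathcal P(C)$ over all isogeny classes of simple $C$ is direct; see the dimension formula for spaces of periods in \cite[Theorem~1.4]{HW}. The intersection of $\Lambda$ with this sum lies in $\mathcal P(C_1)\oplus\dots\oplus\mathcal P(C_k)$ for finitely many $C_j$. The space of periods of $\cA_s$ is the sum of the $\mathcal P(C)$ over its simple factors. So if it meets $\Lambda$ non-trivially, there is a non-zero homomorphism from $B=C_1\times\dots\times C_k$ to $\cA_s$. Here $X=\HH_g$, and the codimension \eqref{eq:siegelcodim} is at least $g>\dim S$. Thus $s$ is atypical for $B$, and Theorem~\ref{thm:main} concludes the proof.\qed

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992).

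\bibitem{Autissier} P.~Autissier, Un lemme matriciel effectif, \emph{Math. Z.} 273 (2013).

\bibitem{BD} F.~Barroero and G.~A.~Dill, On the Zilber--Pink conjecture for complex abelian varieties, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).

\bibitem{Boucksom} S.~Boucksom, On the volume of a line bundle, \emph{Internat. J. Math.} 13 (2002).

\bibitem{CKS} E.~Cattani, A.~Kaplan and W.~Schmid, Degeneration of Hodge structures, \emph{Ann. of Math.} 123 (1986).

\bibitem{CGMM} Z.~Chatzidakis, D.~Ghioca, D.~Masser and G.~Maurin, Unlikely, likely and impossible intersections without algebraic groups, \emph{Rend. Lincei Mat. Appl.} 24 (2013).

\bibitem{DO} C.~Daw and M.~Orr, Unlikely intersections with $E\times\mathrm{CM}$ curves in $\mathcal A_2$, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 22 (2021).

\bibitem{DO2} C.~Daw and M.~Orr, The large Galois orbits conjecture under multiplicative degeneration, preprint, 2023.

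\bibitem{DR} C.~Daw and J.~Ren, Applications of the hyperbolic Ax--Schanuel conjecture, \emph{Compos. Math.} 154 (2018).

\bibitem{Deligne79} P.~Deligne, Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques, \emph{Proc. Sympos. Pure Math.} 33, part 2 (1979).

\bibitem{Gabber} P.~Deligne, Le lemme de Gabber, \emph{Ast\'erisque} 127 (1985).

\bibitem{Dill} G.~A.~Dill, Unlikely intersections between isogeny orbits and curves, \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem{DGH} V.~Dimitrov, Z.~Gao and P.~Habegger, Uniformity in Mordell--Lang for curves, \emph{Ann. of Math.} 194 (2021).

\bibitem{vdDM} L.~van den Dries and C.~Miller, On the real exponential field with restricted analytic functions, \emph{Israel J. Math.} 85 (1994).

\bibitem{EY} B.~Edixhoven and A.~Yafaev, Subvarieties of Shimura varieties, \emph{Ann. of Math.} 157 (2003).

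\bibitem{Faltings} G.~Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, \emph{Invent. Math.} 73 (1983).

\bibitem{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{Gao} Z.~Gao, Mixed Ax--Schanuel for the universal abelian varieties and some applications, \emph{Compos. Math.} 156 (2020).

\bibitem{GR} \'E.~Gaudron and G.~R\'emond, Polarisations et isog\'enies, \emph{Duke Math. J.} 163 (2014).

\bibitem{vG} B.~van Geemen, Half twists of Hodge structures of CM-type, \emph{J. Math. Soc. Japan} 53 (2001).

\bibitem{Habegger} P.~Habegger, Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension, \emph{Invent. Math.} 176 (2009).

\bibitem{HP} P.~Habegger and J.~Pila, O-minimality and certain atypical intersections, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem{HW} A.~Huber and G.~W\"ustholz, \emph{Transcendence and linear relations of 1-periods}, Cambridge University Press, 2022.

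\bibitem{MW} D.~Masser and G.~W\"ustholz, Isogeny estimates for abelian varieties, and finiteness theorems, \emph{Ann. of Math.} 137 (1993).

\bibitem{MPT} N.~Mok, J.~Pila and J.~Tsimerman, Ax--Schanuel for Shimura varieties, \emph{Ann. of Math.} 189 (2019).

\bibitem{Moonen} B.~Moonen, Linearity properties of Shimura varieties, I, \emph{J. Algebraic Geom.} 7 (1998).

\bibitem{OAI} OpenAI, The $E\times\mathrm{CM}$ component of Zilber--Pink for curves in $\mathcal A_2$, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{OAI2} OpenAI, Elliptic squares and Zilber--Pink for curves in $\mathcal A_2$, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{Orr} M.~Orr, Families of abelian varieties with many isogenous fibres, \emph{J. Reine Angew. Math.} 705 (2015).

\bibitem{Papas} G.~Papas, The Zilber--Pink conjecture for curves in $Y(1)^3$, arXiv:2611.39180.

\bibitem{PS} Y.~Peterzil and S.~Starchenko, Definability of restricted theta functions and families of abelian varieties, \emph{Duke Math. J.} 162 (2013).

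\bibitem{PZ} J.~Pila and U.~Zannier, Rational points in periodic analytic sets and the Manin--Mumford conjecture, \emph{Rend. Lincei Mat. Appl.} 19 (2008).

\bibitem{Pink} R.~Pink, A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang, preprint, 2005.

\bibitem{RY} R.~Richard and A.~Yafaev, Generalised Andr\'e--Pink--Zannier conjecture for Shimura varieties of abelian type, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 141 (2025).

\bibitem{Silverberg} A.~Silverberg, Fields of definition for homomorphisms of abelian varieties, \emph{J. Pure Appl. Algebra} 77 (1992).

\bibitem{Zilber} B.~Zilber, Exponential sums equations and the Schanuel conjecture, \emph{J. London Math. Soc.} 65 (2002).

\end{thebibliography}

\end{document}
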